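\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cPH}{\mathcal{PH}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Diff}{\mathrm{Diff}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}

\begin{document}

\title[Accessibility for center bunched diffeomorphisms]{A short proof of the $C^r$-density of accessibility for center bunched partially hyperbolic diffeomorphisms}
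\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Leguil and Pi\~neyr\'ua proved that, for $r\geq 2$, stable accessibility is $C^r$-dense among the dynamically coherent, plaque expansive and strongly bunched partially hyperbolic diffeomorphisms with two-dimensional center. We give a short proof based on Brouwer's fixed point theorem and a dimension count. It works in every center dimension and assumes only center bunching.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Boltzmann's ergodic hypothesis asks that the time averages of a mechanical system agree with its space averages. Hopf \cite{H} saw how to verify it with stable and unstable manifolds, and Anosov \cite{A} extended his method to volume preserving uniformly hyperbolic systems of class $C^2$. Anosov diffeomorphisms form an open set, so they are \emph{stably ergodic}: every $C^2$ volume preserving diffeomorphism that is $C^1$-close to one of them is ergodic. The first example outside this class was found by Grayson, Pugh and Shub \cite{GPS}. It is partially hyperbolic, and it led to the following conjecture.

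\begin{conj}[Pugh--Shub \cite{PS1,PS2}]\label{c:erg}
For $r\geq 2$, the stably ergodic diffeomorphisms are $C^r$-dense among the volume preserving partially hyperbolic diffeomorphisms of a closed connected manifold.
\end{conj}

Pugh and Shub proposed to prove it in two steps. The first is that accessibility implies ergodicity, which Burns and Wilkinson \cite{BW} established under a condition called center bunching. The second is our subject.

\begin{conj}[Pugh--Shub]\label{c:acc}
For $2\leq r\leq\infty$, the stably accessible diffeomorphisms are $C^r$-dense among the partially hyperbolic ones, in both the conservative and the dissipative setting.
\end{conj}

The $C^1$ versions of Conjectures \ref{c:erg} and \ref{c:acc} are theorems of Avila--Crovisier--Wilkinson \cite{ACW} and Dolgopyat--Wilkinson \cite{DW}, respectively. In the $C^r$ topology, the case of a one-dimensional center was settled in \cite{RHRHU,BHHTU}. Leguil and Zhang \cite{LZ} allow any center dimension, for certain dynamically coherent systems that are strongly pinched.

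When the center has dimension two, accessibility classes can be classified \cite{RH,RHV}. Horita--Sambarino \cite{HS} and Avila--Viana \cite{AV} obtained density results in this dimension for skew products and related fibered systems. The work closest to ours is the following theorem. The strongly bunched class $\cPH^r_*(M)$ is discussed in Subsection \ref{s:bunch}.

\begin{theorem}[Leguil--Pi\~neyr\'ua, Theorem A in \cite{LP}]\label{t:LP}
Let $r\geq 2$ be an integer, and let $f\in\cPH^r_*(M)$ be dynamically coherent and plaque expansive, with $\dim E^c_f=2$. Then $f$ is a $C^r$-limit of stably accessible diffeomorphisms. If $f$ preserves volume, they can be taken volume preserving and stably ergodic.
\end{theorem}

The proof in \cite{LP} relies on the classification of accessibility classes, on the $C^1$-continuity of holonomies and of one-dimensional classes, on several constructions of loops, and on the deformation theory and spanning families of \cite{LZ}. The aim of this paper is to prove Theorem \ref{t:LP} without these tools. The argument uses neither a center foliation nor the dimension of the center, so it proves Conjectures \ref{c:erg} and \ref{c:acc} for all center bunched diffeomorphisms.

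\section{Preliminaries}

\subsection{Partially hyperbolic diffeomorphisms}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d$, with volume $\Vol$. For a linear isomorphism $A$, put $m(A):=\|A^{-1}\|^{-1}$. A diffeomorphism $f$ is \emph{partially hyperbolic} if there is a continuous $Df$-invariant splitting $TM=E^s_f\oplus E^c_f\oplus E^u_f$ into nonzero bundles such that, at every point,
\begin{equation}\label{e:ph}
\|Df|_{E^s_f}\|<\min\big(1,m(Df|_{E^c_f})\big),\qquad
\max\big(1,\|Df|_{E^c_f}\|\big)<m(Df|_{E^u_f}).
\end{equation}
The $C^r$ diffeomorphisms of this kind form the set $\cPH^r(M)$. We write $E^{cs}_f:=E^c_f\oplus E^s_f$ and $E^{cu}_f:=E^c_f\oplus E^u_f$.

We use the following classical facts \cite{HPS}. The set $\cPH^1(M)$ is $C^1$-open, and the spaces $E^*_g(x)$ are continuous in $(g,x)\in\cPH^1(M)\times M$. The bundles $E^s_g$ and $E^u_g$ are tangent to unique invariant foliations $\cW^s_g$ and $\cW^u_g$. Their local leaves are $C^1$ disks which depend continuously on $(g,x)$ in the $C^1$ topology.

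\subsection{Center bunching}\label{s:bunch}

We call $f\in\cPH^1(M)$ \emph{center bunched} if, at every point,
\begin{equation}\label{e:cb}
\|Df|_{E^s_f}\|<\frac{m(Df|_{E^c_f})}{\|Df|_{E^c_f}\|},\qquad
\frac{\|Df|_{E^c_f}\|}{m(Df|_{E^c_f})}<m(Df|_{E^u_f}).
\end{equation}
This condition is $C^1$-open, and it holds for $f^{-1}$ whenever it holds for $f$.

Among the inequalities that define $\cPH^r_*(M)$ in \cite{LP} are those of \eqref{e:cb}, with $\|Df|_{E^s_f}\|$ and $m(Df|_{E^u_f})$ raised to a power $\theta\in(0,1)$. Since $\|Df|_{E^s_f}\|<1<m(Df|_{E^u_f})$, every element of $\cPH^r_*(M)$ is center bunched.

\subsection{Accessibility classes}

The \emph{accessibility class} $\Acc_f(x)$ consists of the points that can be reached from $x$ along finitely many arcs, called \emph{legs}, each contained in a leaf of $\cW^s_f$ or $\cW^u_f$. The map $f$ is \emph{accessible} if there is only one class, and \emph{stably accessible} if all diffeomorphisms $C^1$-close to $f$ are accessible.

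\begin{lemma}\label{l:open}
An accessibility class with an interior point is open.
\end{lemma}

\begin{proof}
The union of the leaves of a foliation that meet an open set is open. So the interior of a class is a union of stable leaves, and also a union of unstable leaves. It is therefore empty or equal to the class.
\end{proof}

The next result is needed only for the statement about ergodicity.

\begin{theorem}[Burns--Wilkinson \cite{BW}]\label{t:BW}
If $f\in\cPH^2(M)$ is volume preserving, center bunched and accessible, then it is ergodic.
\end{theorem}

\section{Main results}

\begin{theoalph}\label{t:A}
Let $2\leq r\leq\infty$, and let $f\in\cPH^r(M)$ be center bunched. Every $C^r$-neighbourhood of $f$ contains a stably accessible diffeomorphism $g$. If $f$ preserves $\Vol$, then $g$ can be taken volume preserving and stably ergodic.
\end{theoalph}

By Subsection \ref{s:bunch}, this contains Theorem \ref{t:LP}. It also implies Theorem B of \cite{LP}, on the removal of trivial classes.

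The only property of a non-open class that we use is that it has empty interior. The idea is to compare such classes for $d+1$ nearby diffeomorphisms at once. There are four steps.

\begin{enumerate}
\item A compact nowhere dense subset of $\R^d$ can be pushed into a polyhedron of dimension $d-1$. So if $d+1$ maps $F_0,\dots,F_d$ to $\R^d$ have nowhere dense compact images, the differences $(F_j-F_0)_{1\leq j\leq d}$ can be pushed into a set of dimension $(d+1)(d-1)$. This is less than $d^2$, so they cannot robustly cover a cube of $\R^{d^2}$ (Section \ref{s:euclid}).
\item Near a non-periodic point we build a family of perturbations $f_b$, $b\in\R^{2d}$, and compute how one leg changes with $b$ (Section \ref{s:leg}).
\item Suppose that non-open classes occur near this point for a set of $b$ of positive measure. We select $d+1$ of them, with parameters in general position, and follow the same family of staircase paths in each. The differences of the endpoints robustly cover a cube, contrary to the first step (Section \ref{s:local}).
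\item Compactness gives the global statement (Section \ref{s:global}).
\end{enumerate}

Several ingredients have known sources. Perturbing in the center direction on small sets with long return times, and obtaining stability from a degree argument, go back to \cite{DW}. The use of many independent parameters to treat all base points together comes from \cite{LZ}, where it is credited to Avila. Our Proposition \ref{p:leg} plays the part of the derivative estimate of \cite{LZ} used in \cite{LP}. Its proof combines Perron's method, which stands in for the fake foliations of \cite{BW}, with a finite-difference form of the bunching estimate of \cite{PSW}. Pushing a set into a skeleton is a classical device of dimension theory \cite{HW}. Lemma \ref{l:select} is a version of the dimension bound for sets that are flat at every scale \cite{MV}. To our knowledge, the comparison of $d+1$ systems in steps (1) and (3) is new.

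\section{Two lemmas in Euclidean space}\label{s:euclid}

We write $|\cdot|$ for the Euclidean norm. Let $Q:=([-1,1]^d)^d\subset\R^{d^2}$, and write its points as $t=(t_1,\dots,t_d)$ with $t_j\in[-1,1]^d$.

\begin{lemma}\label{l:top}
Let $F_0,\dots,F_d\colon Q\to\R^d$ be continuous. Suppose that, for some $\alpha>0$ and $q_1,\dots,q_d\in\R^d$,
\[
|F_j(t)-F_0(t)-q_j-\alpha t_j|<\alpha/2\qquad(t\in Q,\ 1\leq j\leq d).
\]
Then one of the sets $F_0(Q),\dots,F_d(Q)$ has an interior point.
\end{lemma}

\begin{proof}
After translating and rescaling the maps, we may assume that $q_j=0$ and $\alpha=1$. If the conclusion fails, the compact set $X:=\bigcup_jF_j(Q)$ is nowhere dense. Tile $\R^d$ by a grid of cubes of diameter $1/8$, and let $\Sigma$ be the union of their boundaries. In each cube, project radially onto the boundary from an interior point not in $X$. This defines a continuous map $\pi\colon X\to\Sigma$ that moves points by at most $1/8$.

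Define $G\colon Q\to\R^{d^2}$ by $G_j:=\pi\circ F_j-\pi\circ F_0$. Then $|G_j(t)-t_j|<3/4$. For each $y\in\frac14Q$, the map $t\mapsto y+t-G(t)$ therefore sends $Q$ into itself. By Brouwer's theorem it has a fixed point, and so $G(Q)\supset\frac14Q$.

On the other hand, $G(Q)$ lies in a linear image of $\Sigma^{d+1}$. Hence it is covered by countably many affine subspaces of dimension at most $(d+1)(d-1)=d^2-1$, and it has measure zero. This is a contradiction.
\end{proof}

The second lemma will select the $d+1$ diffeomorphisms to be compared.

\begin{lemma}\label{l:select}
There is $\kappa=\kappa(d)\in(0,1)$ with the following property. Let $Z\subset\R^{2d}\times\R^d$ be a compact set whose projection to $\R^{2d}$ has positive measure. Then, for some arbitrarily small values of $\delta>0$, there are points $(b_0,x_0),\dots,(b_d,x_d)\in Z$ at mutual distance at most $\delta$, and linear forms $\ell_1,\dots,\ell_d$ on $\R^{2d}$ of norm at most $1/d$, such that for $1\leq i,j\leq d$,
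\[
\ell_i(b_j-b_0)=\begin{cases}\kappa\delta&\text{if }i=j,\\ 0&\text{if }i\neq j.\end{cases}
\]
\end{lemma}

\begin{proof}
Cut a cube of diameter $\delta$ in $\R^{3d}$ into $n^{3d}$ equal subcubes. By comparing volumes, at most $C_dn^{2d-1}$ of them meet the $\delta/n$-neighbourhood of a given affine subspace of dimension less than $2d$, where $C_d\geq1$ depends only on $d$. Fix an integer $n\geq2C_d$.

Call the cube \emph{rich} if it contains points $(b_0,x_0),\dots,(b_d,x_d)$ of $Z$ such that each $b_j$, $j\geq1$, is at distance at least $\delta/n$ from the affine span of $b_0,\dots,b_{j-1}$. If a cube meets $Z$ and is not rich, an attempt to choose these points one at a time stops early. The part of $Z$ in the cube then lies within $\delta/n$ of a set $L\times\R^d$, where $L$ is an affine subspace of dimension at most $d-1$. Hence $Z$ meets at most $n^{2d}/2$ of the subcubes.

Suppose that no sufficiently small cube is rich. Cover $Z$ by finitely many such cubes and subdivide $k$ times. This covers $Z$ by $O(2^{-k}n^{2dk})$ cubes of side $O(n^{-k})$. The projection of $Z$ then has measure $O(2^{-k})$ for all $k$, contrary to the hypothesis.

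So there are arbitrarily small rich cubes. In such a cube, the vectors $(b_j-b_0)/\delta$ have norm at most $1$ and span a parallelepiped of $d$-dimensional volume at least $n^{-d}$. Each of them is therefore at distance at least $n^{-d}$ from the span of the others. This gives the forms $\ell_i$, with $\kappa:=n^{-d}/d$.
\end{proof}

\section{Variation of stable and unstable legs}\label{s:leg}

In this section and the next, $f\in\cPH^2(M)$ is center bunched and $p$ is a non-periodic point of $f$.

\subsection{Moves in a chart}

Take a smooth chart centered at $p$ in which $\Vol$ is a constant multiple of Lebesgue measure and $E^s_f(p),E^c_f(p),E^u_f(p)$ are coordinate subspaces. Call these subspaces $\E^s,\E^c,\E^u$, and write $v=v^s+v^c+v^u$ for $v\in\R^d$.

For $(g,x,a)$ in a small neighbourhood of $(f,0,0)$ in $\Diff^1(M)\times\R^d\times\E^s$, let $S_g(x,a)$ be the point $y$ of the local leaf of $\cW^s_g$ through $x$ such that $(y-x)^s=a$. For $a\in\E^u$, define $U_g(x,a)$ in the same way with $\cW^u_g$. We call $S_g(\cdot,a)$ and $U_g(\cdot,a)$ the stable and unstable \emph{$g$-moves with vector $a$}. They are continuous in $(g,x,a)$. The leaves are almost parallel to $\E^s$ and $\E^u$, so
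\begin{equation}\label{e:move}
S_g(x,a)=x+a+o(|a|),\qquad U_g(x,a)=x+a+o(|a|)
\qquad\text{as }(g,x,a)\to(f,0,0).
\end{equation}

\subsection{Construction of the perturbations}

Let $N:=2d\dim\E^c$, and let $\Lambda_1,\dots,\Lambda_N$ be the elementary matrices, which form a basis of $\mathrm{Hom}(\R^{2d},\E^c)$. Pick coordinate vectors $e^s\in\E^s$ and $e^u\in\E^u$, with corresponding coordinate functions $\xi$ and $\eta$. Let $\chi_i$ be a polynomial equal to $1$ at $i$ and to $0$ at the other points of $\{1,\dots,N\}$. For $b\in\R^{2d}$, set
\begin{equation}\label{e:V}
V_b(x):=-\xi(x)\sum_{i=1}^N\chi_i(\eta(x))\,\Lambda_ib\qquad(|x|\leq4N).
\end{equation}
This field takes values in $\E^c$ and does not depend on $x^c$, so it is divergence free. Extend it to a smooth, compactly supported, divergence free field on $\R^d$, still linear in $b$. To do so, cut off a primitive of the associated closed $(d-1)$-form.

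For small $\sigma>0$, let $\phi_b$ be the time-one map of the field $x\mapsto V_b(x/\sigma)$, extended to $M$ by the identity. It preserves $\Vol$, it is supported in a ball of radius $O(\sigma)$ about $p$, and $\phi_b^{-1}=\phi_{-b}$. For $|b|,|b'|\leq\sigma^3$ we have
\begin{gather}
\|\phi_{b'}-\phi_b\|_{C^k}=O(\sigma^{-k}|b'-b|)\qquad(k=0,1,2),\label{e:size}\\
\phi_b(x)=x+V_b(x/\sigma)\qquad(|x|\leq3N\sigma).\label{e:shear}
\end{gather}
Indeed, $\phi_b(x)=\sigma\Phi_{b/\sigma}(x/\sigma)$, where $\Phi_\beta$ is the time-one map of $V_\beta$ and does not depend on $\sigma$. This gives \eqref{e:size}. Formula \eqref{e:shear} holds because the field \eqref{e:V} is constant along its own orbits.

From now on we let $\sigma$ tend to $0$, and we consider all $h\in\Diff^2(M)$ and $b,b',\delta$ with
\[
d_{C^2}(h,f)\leq\sigma,\qquad |b|,|b'|\leq\sigma^3,\qquad 0<\delta\leq\sigma^3,\qquad |b'-b|\leq\delta.
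\]
Our perturbations are the maps
\[
f_b:=h\circ\phi_b .
\]
By \eqref{e:size}, they tend to $f$ in the $C^2$ topology. The symbols $O(X)$ and $o(X)$ denote quantities of norm at most $CX$ and $\varepsilon(\sigma)X$, where $\varepsilon(\sigma)\to0$. The constant $C$ and the function $\varepsilon$ depend only on $f$, the chart, $V$, and the constant $K$ below. In particular they do not depend on $h,b,b',\delta$.

\subsection{Variation of one leg}

The next lemma says that, after a small unstable correction, the stable legs of two perturbations are almost translates of each other. It is the only place where center bunching enters the proof of accessibility.

\begin{lemma}\label{l:par}
Let $g:=\phi_b\circ h$ and $g':=\phi_{b'}\circ h$. Fix $K\geq1$, and let $\sigma$ be small. For $|x|\leq K\sigma$ and $|x'-x|\leq K\delta$, there is a vector $\zeta\in\E^u$, continuous in $(x,x')$ and of size $O(\delta)$, such that $x'':=U_{g'}(x',\zeta)$ satisfies
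\[
S_{g'}(x'',a)-x''=S_g(x,a)-x+o(\delta)\qquad(a\in\E^s,\ |a|\leq\sigma).
\]
\end{lemma}

\begin{proof}
\emph{Rates and charts.} For $\tau\in(0,1)$, consider the continuous functions
\[
\nu:=\tau^{-1}\|Df|_{E^s_f}\|,\qquad
\mu:=\tau^{-2}\max\big(1,\|Df|_{E^c_f}\|\big),\qquad
\lambda:=\nu\mu .
\]
By \eqref{e:ph} and \eqref{e:cb}, we can fix $\tau$ so close to $1$ that
\[
\nu<1,\qquad \mu<\tau\,m(Df|_{E^u_f}),\qquad \lambda<\tau\,m(Df|_{E^c_f}).
\]
Put $x_n:=g^n(x)$, $A_n:=D_{x_n}g$ and $\mu_n:=\prod_{0\leq k<n}\mu(x_k)$, and define $\nu_n$ and $\lambda_n$ likewise. Note that $\mu_n\geq\tau^{-n}$. Let $P^*$ denote the projections given by the splitting of $g$. On $T_{x_n}M$, let $\|v\|$ be the largest of the Riemannian norms of $P^sv$, $P^cv$ and $P^uv$. For small $\sigma$,
\begin{align}
\|A_n|_{E^{cs}_g}\|&\leq\tau\mu(x_n), & \|A_n^{-1}|_{E^u_g}\|&\leq\tau/\mu(x_n),\label{e:mu}\\
\|A_n|_{E^s_g}\|&\leq\tau\lambda(x_n), & \|A_n^{-1}|_{E^{cu}_g}\|&\leq\tau/\lambda(x_n).\label{e:lambda}
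\end{align}

Use the chart $v\mapsto x+v$ at $x_0$, and the chart $\exp_{x_n}$ at $x_n$ for $n\geq1$. Let $G_n$ and $G_n'$ be the expressions of $g$ and $g'$ from the $n$-th chart to the next. They have uniformly bounded $C^2$ norms, with $G_n(0)=0$ and $DG_n(0)=A_n$. By \eqref{e:size}, the map $G_n'-G_n$ has size $O(\delta)$ and Lipschitz constant $O(\delta/\sigma)$.

Let $\epsilon:=(1-\tau)/2$. Fix $\rho>0$, independent of $\sigma$, such that the following hold for small $\sigma$.
\begin{itemize}
\item On the ball of radius $3\rho$ in the $n$-th chart, $G_n'-A_n$ is $\epsilon/2$-Lipschitz, and the derivatives of $g$ and $g'$ have Riemannian norm at most $\nu(x_n)$ on their respective stable bundles.
\item In the chart at $x_0$, the local leaf of $\cW^u_{g'}$ through $x'$ is the graph of a $1/4$-Lipschitz map $\Gamma$ from the $\rho$-ball of $E^u_g(x)$ to $E^{cs}_g(x)$.
\end{itemize}
Since $x'-x=O(\delta)$, we have $\Gamma(0)=O(\delta)$.

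\smallskip
\emph{Step 1: choice of $x''$.} We look for a point of $\cW^u_{g'}(x')$ whose orbit leaves that of $x$ no faster than $\mu_n$. Let $\pi$ be the radial retraction onto the $\rho$-ball, which is $2$-Lipschitz. Then $R_n:=(G_n'-A_n)\circ\pi$ is $\epsilon$-Lipschitz, and $R_n(0)=O(\delta)$. For sequences $v_n\in T_{x_n}M$, $n\geq0$, consider the equations
\begin{align*}
P^{cs}v_0&=\Gamma(\pi P^uv_0),\\
P^{cs}v_{n+1}&=P^{cs}\big(A_nv_n+R_n(v_n)\big),\\
P^uv_n&=A_n^{-1}P^u\big(v_{n+1}-R_n(v_n)\big).
\end{align*}
The right-hand sides define an operator on the Banach space of sequences with finite norm $\sup_n\|v_n\|/\mu_n$. By \eqref{e:mu}, the three lines have Lipschitz constants at most $1/2$, $\tau+\epsilon$ and $\tau+\epsilon$ in this norm. The operator is thus a contraction, and it sends $0$ to a sequence of norm $O(\delta)$. Its fixed point satisfies, for a uniform constant $C_1$,
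\[
\|v_n\|\leq C_1\delta\mu_n,\qquad v_{n+1}=A_nv_n+R_n(v_n).
\]
Each term of each iterate of the zero sequence is continuous in $(x,x')$, and these iterates converge uniformly. So $v_0$ is continuous in $(x,x')$. By the first equation, $x'':=x+v_0$ lies on the local unstable leaf of $x'$. We set $\zeta:=(x''-x')^u=O(\delta)$.

Let $T$ be the largest integer with $C_1\delta\mu_T\leq\rho$. Then $1/\mu_T=O(\delta)$. For $n\leq T$ we have $\|v_n\|\leq\rho$, so $v_n$ represents $(g')^n(x'')$ in the $n$-th chart.

\smallskip
\emph{Step 2: comparison of the legs.} Let $y:=S_g(x,a)$ and $y':=S_{g'}(x'',a)$. The stable legs from $x$ to $y$ and from $x''$ to $y'$ have length $O(\sigma)$. By induction on $n\leq T$, their $n$-th images under $g$ and $g'$ have length $O(\sigma\nu_n)$ and stay in the $2\rho$-ball of the $n$-th chart. So $g^n(y)$ and $(g')^n(y')$ are represented by vectors $y_n$ and $v_n+y_n'$, where $y_n,y_n'=O(\sigma\nu_n)$. Put
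\[
w_n:=y_n'-y_n,\qquad W:=\max_{0\leq n\leq T}\|w_n\|/\lambda_n .
\]
We must show that $w_0=o(\delta)$.

For $n<T$, the vector $w_{n+1}=G_n'(v_n+y_n')-G_n'(v_n)-G_n(y_n)$ is the sum of the three terms
\begin{align*}
G_n(y_n')-G_n(y_n)&=A_nw_n+O(\sigma\|w_n\|),\\
G_n(v_n+y_n')-G_n(v_n)-G_n(y_n')&=O(\|v_n\|\,\|y_n'\|)=O(\sigma\delta\lambda_n),\\
(G_n'-G_n)(v_n+y_n')-(G_n'-G_n)(v_n)&=O(\delta\nu_n)=O(\tau^n\delta\lambda_n).
\end{align*}
For fixed $n$, the points $h((g')^n(x''))$ and $h((g')^n(y'))$ tend uniformly to $f^{n+1}(p)\neq p$ as $\sigma\to0$. They eventually avoid the supports of $\phi_b$ and $\phi_{b'}$. The third term therefore vanishes for $n<n_0(\sigma)$, where $n_0(\sigma)\to\infty$, and so it is $o(\delta\lambda_n)$ uniformly in $n$. Altogether,
\[
\|w_{n+1}-A_nw_n\|\leq o(\delta+W)\,\lambda_n\qquad(0\leq n<T).
\]
Together with \eqref{e:lambda}, this gives
\[
\frac{\|P^sw_{n+1}\|}{\lambda_{n+1}}\leq\tau W+o(\delta+W),\qquad
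\frac{\|P^{cu}w_n\|}{\lambda_n}\leq\tau W+o(\delta+W)\qquad(0\leq n<T).
\]
It remains to bound $P^sw_0$ and $P^{cu}w_T$. Both moves have vector $a$, so $w_0\in\E^c\oplus\E^u$. This space makes an angle $o(1)$ with $E^{cu}_g(x)$, and hence $P^sw_0=o(W)$. At the other end,
\[
\|w_T\|/\lambda_T=O(\sigma\nu_T/\lambda_T)=O(\sigma/\mu_T)=O(\sigma\delta).
\]
We conclude that $W\leq\tau W+o(\delta+W)$. As $W$ is finite and $\tau<1$ is fixed, $W=o(\delta)$.
\end{proof}

We now pass to the maps $f_b$.

\begin{prop}\label{p:leg}
Fix $K\geq1$, and let $\sigma$ be small. Let $|x|\leq2N\sigma$ and $|x'-x|\leq K\delta$. Let $y$ be the image of $x$ under an $f_b$-move with vector $a$, where $|a|\leq\sigma$. Then two $f_{b'}$-moves, with vectors continuous in $(x,x',a)$, take $x'$ to a point $y'=y+O(\delta)$ such that
\[
(y'-y)^c=(x'-x)^c+o(\delta)+
\begin{cases}
0&\text{for an unstable move},\\
V_{b'-b}(x/\sigma)-V_{b'-b}(y/\sigma)&\text{for a stable move}.
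\end{cases}
\]
\end{prop}

\begin{proof}
\emph{Unstable move.} We have $f_b^{-1}=\phi_{-b}\circ h^{-1}$. About $h$ and $\phi_b$, the proof of Lemma \ref{l:par} used only the convergence $h\to f$ in $C^2$, the size of the support, and \eqref{e:size}. So the lemma applies to $f^{-1}$, $f_b^{-1}$ and $f_{b'}^{-1}$, with $s$ and $u$ exchanged. It gives a vector $\zeta\in\E^s$ of size $O(\delta)$. By \eqref{e:move}, the point $y':=U_{f_{b'}}(S_{f_{b'}}(x',\zeta),a)$ satisfies
\[
y'-y=x'-x+\zeta+o(\delta).
\]
Since $\zeta^c=0$, this is the claim.

\emph{Stable move.} The map $\phi_b$ conjugates $f_b$ to $g=\phi_b\circ h$. By \eqref{e:shear}, it changes only the center coordinates on the ball of radius $3N\sigma$, which contains all the legs considered here. It therefore conjugates each of these $f_b$-moves to the $g$-move with the same vector. The same holds for $b'$ and $g'$.

Apply Lemma \ref{l:par}, with a larger $K$, to $\phi_b(x)$ and $\phi_{b'}(x')$. It gives a vector $\zeta\in\E^u$ of size $O(\delta)$. By \eqref{e:move}, the point $y':=S_{f_{b'}}(U_{f_{b'}}(x',\zeta),a)$ satisfies
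\[
\phi_{b'}(y')-\phi_b(y)=\phi_{b'}(x')-\phi_b(x)+\zeta+o(\delta).
\]
By \eqref{e:size}, it follows that $y'-y=O(\delta)$. Also $D\phi_{b'}=\mathrm{Id}+o(1)$, so \eqref{e:shear} gives
\[
\phi_{b'}(x')-\phi_b(x)=x'-x+V_{b'-b}(x/\sigma)+o(\delta),
\]
and the same formula with $y,y'$ in place of $x,x'$. Substituting both formulas and taking center components gives the claim.
\end{proof}

\section{Local accessibility}\label{s:local}

Let $\cN$ be the closure in $\cPH^1(M)\times M$ of the set of pairs $(g,x)$ for which $\Acc_g(x)$ is not open. Taking the closure is what will give stability.

\begin{prop}\label{p:local}
If $\sigma$ is small enough, then for every $h$ with $d_{C^2}(h,f)\leq\sigma$, the compact set
\[
Z:=\big\{(b,x)\in\R^{2d}\times\R^d:\ |b|\leq\sigma^3,\ |x|\leq\sigma^3,\ (f_b,x)\in\cN\big\}
\]
projects to a set of measure zero in $\R^{2d}$.
\end{prop}

\begin{proof}
Suppose not. Lemma \ref{l:select} provides $\delta\leq\sigma^3$, points $(b_j,x_j)\in Z$ and forms $\ell_j$. For $t\in Q$, consider the linear map $\beta\mapsto\sum_j\ell_j(\beta)\,t_j^c$ from $\R^{2d}$ to $\E^c$, and write it as $\sum_i\theta_i(t)\Lambda_i$. The entries $\theta_i(t)$ are continuous and lie in $[-1,1]$, and
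\begin{equation}\label{e:theta}
\sum_{i=1}^N\theta_i(t)\Lambda_i(b_j-b_0)=\kappa\delta\,t_j^c\qquad(1\leq j\leq d).
\end{equation}

\emph{The staircase.} Starting at $x_0$, perform the $2N$ alternating unstable and stable $f_{b_0}$-moves with vectors
\[
\sigma e^u,\quad \sigma\theta_1(t)e^s,\quad \sigma e^u,\quad \sigma\theta_2(t)e^s,\quad\dots,\quad \sigma e^u,\quad \sigma\theta_N(t)e^s .
\]
Call the endpoint $F_0(t)$. By \eqref{e:move}, each corner is within $o(\sigma)$ of the corresponding partial sum of these vectors, and so has norm at most $2N\sigma$. If the $i$-th stable move goes from $x$ to $y$, then $\eta(x/\sigma)$ and $\eta(y/\sigma)$ are $i+o(1)$, while $\xi(y/\sigma)-\xi(x/\sigma)=\theta_i(t)$. By \eqref{e:V},
\begin{equation}\label{e:step}
V_\beta(x/\sigma)-V_\beta(y/\sigma)=\theta_i(t)\Lambda_i\beta+o(|\beta|)\qquad(\beta\in\R^{2d}).
\end{equation}

\emph{Following the staircase with $f_{b_j}$.} Let $1\leq j\leq d$. Apply Proposition \ref{p:leg} to the $2N$ moves in turn, with $b=b_0$ and $b'=b_j$, starting from $x'=x_j$. The constant $K$ is enlarged each time, but $N$ is fixed. We obtain $4N$ moves of $f_{b_j}$ leading from $x_j$ to a point $Y_j(t)=F_0(t)+O(\delta)$. By \eqref{e:step} and \eqref{e:theta},
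\[
(Y_j(t)-F_0(t))^c=q_j+\kappa\delta\,t_j^c+o(\delta),\qquad\text{where }q_j:=(x_j-x_0)^c .
\]
To adjust the other coordinates, put $D:=F_0(t)+\kappa\delta\,t_j-Y_j(t)=O(\delta)$. From $Y_j(t)$, make two more $f_{b_j}$-moves, with vectors $D^u$ and $D^s$. By \eqref{e:move}, the new endpoint is $F_j(t)=Y_j(t)+D^u+D^s+o(\delta)$. Hence
\begin{equation}\label{e:diff}
F_j(t)-F_0(t)=q_j+\kappa\delta\,t_j+o(\delta).
\end{equation}
Since $\kappa$ depends only on $d$, the error is at most $\kappa\delta/4$ once $\sigma$ is small. The required smallness does not depend on $h$, on $\delta$, or on the chosen points.

\emph{The contradiction.} For each $0\leq j\leq d$, the point $F_j(t)$ is reached from $x_j$ by a fixed number of $f_{b_j}$-moves whose vectors are continuous in $t$. As $(f_{b_j},x_j)\in\cN$, there is a pair $(g_j,z_j)$ arbitrarily close to it such that $\Acc_{g_j}(z_j)$ is not open. Starting at $z_j$, perform the $g_j$-moves with the same vectors. This defines a continuous map
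\[
\widetilde F_j\colon Q\to\Acc_{g_j}(z_j).
\]
Moves are continuous in all their arguments and $Q$ is compact, so we can arrange that $|\widetilde F_j-F_j|<\kappa\delta/8$ on $Q$. By \eqref{e:diff}, the maps $\widetilde F_j$ satisfy the hypothesis of Lemma \ref{l:top} with $\alpha=\kappa\delta$. So one of the classes $\Acc_{g_j}(z_j)$ has an interior point, which contradicts Lemma \ref{l:open}.
\end{proof}

For a compact set $B\subset M$, let
\[
\cG(B):=\{g\in\cPH^1(M):\ (g,x)\notin\cN\text{ for all }x\in B\}.
\]
This set is $C^1$-open, because $\cN$ is closed and $B$ is compact. If $g\in\cG(B)$, every accessibility class of $g$ that meets $B$ is open.

\begin{corollary}\label{c:local}
There are a compact neighbourhood $B$ of $p$ and a $C^2$-neighbourhood $\cV$ of $f$ with the following property. For $2\leq r\leq\infty$, every $h\in\cV$ of class $C^r$ is a $C^r$-limit of elements of $\cG(B)$, and these can be taken volume preserving if $h$ is.
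\end{corollary}

\begin{proof}
Fix $\sigma$ as in Proposition \ref{p:local}. Let $B:=\{|x|\leq\sigma^3\}$, and let $\cV$ be the $C^2$-ball of radius $\sigma$ about $f$. For $h\in\cV$, we have $h\circ\phi_b\in\cG(B)$ for almost every small $b$. With $\sigma$ fixed, $h\circ\phi_b\to h$ in the $C^r$ topology as $b\to0$, and $\phi_b$ preserves $\Vol$.
\end{proof}

\section{\texorpdfstring{$C^r$}{Cr}-density of accessibility}\label{s:global}

\begin{proof}[Proof of Theorem \ref{t:A}]
Two periodic points on the same unstable leaf are backward asymptotic, and hence equal. So the local unstable leaf of any $x\in M$ contains a non-periodic point $p$. Let $B_x$ and $\cV_x$ be given by Corollary \ref{c:local} for this point. By continuity of local unstable leaves, there are an open neighbourhood $O_x$ of $x$ and a $C^1$-open neighbourhood $\cU_x$ of $f$ such that $\cW^u_g(y)$ meets $B_x$ for all $y\in O_x$ and $g\in\cU_x$.

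Cover $M$ by finitely many sets $O_{x_1},\dots,O_{x_k}$, and consider the $C^1$-open set
\[
\mathcal A:=\bigcap_{i=1}^k\big(\cU_{x_i}\cap\cG(B_{x_i})\big).
\]
If $g\in\mathcal A$, each accessibility class of $g$ meets some $B_{x_i}$, and is therefore open. Since $M$ is connected, $g$ is accessible. Thus every element of $\mathcal A$ is stably accessible.

Let $\mathcal O$ be a $C^r$-open neighbourhood of $f$ in $\Diff^r(M)$, or in $\Diff^r(M,\Vol)$ in the conservative case. Take it so small that it lies in all the sets $\cU_{x_i}$ and $\cV_{x_i}$ and consists of center bunched maps. By Corollary \ref{c:local}, each of the finitely many sets $\cG(B_{x_i})\cap\mathcal O$ is open and dense in $\mathcal O$. Their intersection therefore contains some $g$, and $g\in\mathcal A\cap\mathcal O$.

Finally, all diffeomorphisms $C^1$-close to $g$ are accessible and center bunched. In the conservative case, Theorem \ref{t:BW} shows that $g$ is stably ergodic.
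\end{proof}

\end{document}
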